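\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[table]{xcolor}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zero}{\mathbf{0}}
\DeclareMathOperator{\sgn}{sgn}

\title{Surjective cellular automata with aperiodic fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under a surjective one-dimensional cellular automaton, every periodic configuration has a periodic preimage. Whether this holds in higher dimension is a long-standing question, recorded among the open problems of Kari's 2005 survey.

We show that it fails in every dimension $d\geq 2$. We construct a surjective cellular automaton on $\Z^2$ for which no preimage of the all-zero configuration has a non-zero period. Aperiodicity can therefore be forced by a system of local equations that is solvable for every right-hand side. The proof simulates a self-stabilising process that sweeps each row in both directions and eventually breaks any given period.

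Counterexamples exist over every alphabet with at least two letters and can be taken bijective on finite configurations, which answers a second question from the same survey. We also prove that the existence of a periodic preimage under a surjective automaton is undecidable.
\end{abstract}

\section{Introduction}

A non-empty subshift of finite type (SFT) on $\Z$ contains a periodic configuration. On $\Z^2$ this is false \cite{Berger,Robinson}, and aperiodic SFTs underlie most undecidability results about tilings. Aperiodicity is itself hard to detect. Deciding whether an SFT contains an aperiodic configuration is $\Pi^0_1$-complete on $\Z^2$ \cite{GHV}, and Callard and Hellouin de Menibus showed that it is $\Sigma^1_1$-complete on $\Z^d$ for $d\geq4$ \cite{CH}. Their work is part of an effort to find out which restrictions on a subshift prevent it from enforcing aperiodicity and computation, and in which dimensions.

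This paper considers a restriction that makes the Domino problem trivial. Every SFT can be written as the solution set of an equation $G(x)=\zero$, where $G$ is a cellular automaton and $\zero$ is a uniform configuration. Suppose that $G$ is surjective, so that $G(x)=y$ can be solved for \emph{every} $y$. \emph{Must there be a periodic solution whenever $y$ is periodic?}\medskip

This is a classical question about cellular automata. Write $G_P$ and $G_F$ for the restrictions of $G$ to fully periodic and to finite configurations. The study of the implications between injectivity and surjectivity of $G$, $G_P$ and $G_F$ began with the Garden of Eden theorem \cite{Moore,Myhill}. All of them are settled in dimension~1. In higher dimension, the work of Kari \cite{Kari94} and Durand \cite{Durand} left three undecided, and these are stated as open problems in \cite{Kari05}:
\begin{enumerate}
\item Does injectivity of $G_P$ imply surjectivity of $G_F$?
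\item Does surjectivity of $G_F$ imply surjectivity of $G_P$?
\item Does surjectivity of $G$ imply surjectivity of $G_P$?
\end{enumerate}
To our knowledge, all three have remained open. The closest result we know is due to Salo and T\"orm\"a \cite{SaloTorma}: in the Game of Life, some periodic configuration has preimages but no periodic one. That automaton is not surjective.\medskip

We answer the second and third questions negatively, in every dimension $d\geq2$. The difficulty is that an aperiodic tile set works by rejecting faulty patterns, whereas the equations we use have a solution on every finite region, whatever surrounds it. We make the equations repair faults instead. Reading a configuration as a sequence of rows, a fault splits the row into segments, and the segments then merge forever. In a periodic configuration they would eventually run out.

Several ingredients come from earlier work. Proving surjectivity through an acyclic order of dependence between cells is an idea used in \cite{Kari94}. Our aperiodic layer is a variant of Robinson's tiling \cite{Robinson}. It is made deterministic by diagonal signals, as in \cite{Kari92}, and its three families of lines resemble those of \cite{SocolarTaylor}. Merging segments appear in constructions of limit measures \cite{BDPST,HS}, and recovery from an arbitrary initial state is Dijkstra's self-stabilisation \cite{Dijkstra}. The new point is that the fibres of a surjective automaton can simulate instantaneous communication in \emph{both} directions along a row, and that this suffices to exclude all periodic behaviour.

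The rest of the paper is organised as follows.
\begin{itemize}
\item Section~\ref{sec:def} fixes definitions and notation;
\item Section~\ref{sec:main} constructs a surjective automaton on $\Z^2$ with an aperiodic fibre;
\item Section~\ref{sec:finite} extends the result to finite configurations, all alphabets and all dimensions;
\item Section~\ref{sec:undec} proves that the periodic Domino problem is undecidable for such fibres;
\item Section~\ref{sec:complexity} is a side remark, proving a conjecture of \cite{CH} on pattern complexity.
\end{itemize}

The table gives the resulting status of the implications, with the new answers shaded.

\begin{center}
\begin{tabular}{l|c|c}
Implication & $d=1$ & $d\geq 2$\\ \hline
$G_P$ injective $\Rightarrow$ $G$ injective & true & false \cite{Kari94}\\
$G$ surjective $\Rightarrow$ $G_P$ surjective & true & \cellcolor{blue!15}false\\
$G_F$ surjective $\Rightarrow$ $G_P$ surjective & true & \cellcolor{blue!15}false\\
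$G_P$ injective $\Rightarrow$ $G_F$ surjective & true & open
\end{tabular}
\end{center}

\section{Definitions and notations}\label{sec:def}

\subsection{Subshifts}

Fix a finite alphabet $\Sigma$. A \emph{configuration} is an element of the compact space $\Sigma^{\Z^d}$, and a \emph{pattern} is a map from a finite subset of $\Z^d$ to $\Sigma$. A \emph{subshift} is the set of configurations avoiding all translates of a family of patterns. It is an \emph{SFT} if this family can be chosen finite.

\begin{definition}[Periodicity]
A \emph{period} of $x\in\Sigma^{\Z^d}$ is a vector $p\neq0$ such that $x_{v+p}=x_v$ for all $v$. The configuration $x$ is \emph{aperiodic} if it has no period, and \emph{fully periodic} if it has $d$ linearly independent periods.
\end{definition}

We write the cells of $\Z^2$ as $(i,t)$ and think of the row index $t$ as time. A period $(N,0)$ with $N\geq1$ is \emph{horizontal}. Every fully periodic configuration has a horizontal period. We use the following classical fact.

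\begin{proposition}[see {\cite[Section 11.1]{GS}}]\label{prop:oneperiod}
If a $\Z^2$ SFT contains a configuration with a period, then it contains a fully periodic configuration.
\end{proposition}

We write $\nu(n)$ for the $2$-adic valuation of $n$, with $\nu(0)=\infty$. The bracket $[\mathcal P]$ equals $1$ if the statement $\mathcal P$ holds and $0$ otherwise.

\subsection{Cellular automata}

\begin{definition}[Cellular automaton]
A \emph{cellular automaton} is a map $G:\Sigma^{\Z^d}\to\Sigma^{\Z^d}$ of the form $G(x)_v=g\big((x_{v+u})_{u\in U}\big)$, where $U\subseteq\Z^d$ is finite and $g:\Sigma^U\to\Sigma$. The \emph{fibre} of a configuration $y$ is the set $G^{-1}(y)$.
\end{definition}

Our alphabets contain a distinguished letter $0$, and $\zero$ is the configuration equal to $0$ everywhere. The fibre $G^{-1}(\zero)$ is an SFT.

The automaton $G$ maps the set of fully periodic configurations into itself, and we call this restriction $G_P$. The periods are not fixed: surjectivity of $G_P$ allows a preimage to have much larger periods than its image. A configuration is \emph{finite} if it differs from $\zero$ in finitely many cells. When $G(\zero)=\zero$, the automaton maps the set of finite configurations into itself, and we call this restriction $G_F$. Finite configurations are dense, so surjectivity of $G_F$ implies surjectivity of $G$.

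\section{A surjective automaton on \texorpdfstring{$\Z^2$}{Z2} with an aperiodic fibre}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a surjective cellular automaton $G$ on $\Z^2$ such that every configuration of $G^{-1}(\zero)$ is aperiodic.
\end{theorem}

The proof has four parts:
\begin{enumerate}
\item Section~\ref{sec:programs}: a model of computation whose runs form the fibre of a surjective automaton;
\item Section~\ref{sec:tiling}: an aperiodic tiling that grows deterministically from a single cell;
\item Section~\ref{sec:process}: a program $\mathcal S$ in which pieces of this tiling absorb one another;
\item Section~\ref{sec:proof}: the proof that no run of $\mathcal S$ has a period.
\end{enumerate}

\subsection{Sweep programs}\label{sec:programs}

Let $\Sigma=\Sigma_1\times\dots\times\Sigma_m$. The $k$-th component $x^k$ of a configuration $x\in\Sigma^{\Z^2}$ is called its $k$-th \emph{layer}.

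\begin{definition}[Sweep program]
A \emph{sweep program} of radius $\rho\geq1$ consists, for each $k\leq m$, of a sign $\varepsilon_k\in\{-1,1\}$ and a local rule $g_k$ with values in $\Sigma_k$. The value $g_k(x;i,t)$ is a fixed function of:
\begin{itemize}
\item all layers of the cells $(i+j,t-1)$, for $|j|\leq\rho$;
\item layers $1,\dots,k-1$ of the cells $(i+j,t)$, for $|j|\leq\rho$;
\item layer $k$ of the cell $(i+\varepsilon_k,t)$.
\end{itemize}
A \emph{run} is a configuration $x$ such that $x^k_{i,t}=g_k(x;i,t)$ for all $i,t,k$.
\end{definition}

Each layer of a row is thus written by a finite automaton that crosses the whole row, in a direction that depends on the layer. This automaton comes from infinity and has no initial state, so a row may have several successors.

Identify each $\Sigma_k$ with a cyclic group. The \emph{automaton of the program} is the cellular automaton $G$ given by
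\[ G(x)^k_{i,t}=x^k_{i,t}-g_k(x;i,t). \]
The fibre $G^{-1}(\zero)$ is exactly the set of runs.

\begin{lemma}\label{lem:solve}
Let $G$ be the automaton of a sweep program. For every finite $S\subseteq\Z^2$ and all configurations $y,z$, there is exactly one configuration $x$ with $x=z$ outside $S$ and $G(x)=y$ on $S$. In particular, $G$ is surjective.
\end{lemma}

\begin{proof}
Order the variables $x^k_{i,t}$ lexicographically by $(t,k,-\varepsilon_k i)$. Then $g_k(x;i,t)$ only involves variables that come strictly before $x^k_{i,t}$. The finitely many equations
\[ x^k_{i,t}=y^k_{i,t}+g_k(x;i,t),\qquad (i,t)\in S,\quad 1\leq k\leq m,\]
therefore determine the unknowns one after the other. It follows that the image of $G$ is dense. It is also compact, so $G$ is surjective.
\end{proof}

\paragraph{Why both directions are needed.}
Suppose that $\varepsilon_k=-1$ for all $k$, and look for a run of the form $x^k_{i,t}=w^k_{\,i+(\rho+1)(k+mt)}$ with $w\in\Sigma^\Z$. The equations then express $w_j$ as a fixed function of finitely many earlier letters of $w$. Such a recurrence has a periodic solution, which gives a fully periodic run. The same holds if all signs are $+1$. Our program must therefore sweep in both directions.

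\subsection{\texorpdfstring{$\Theta$}{Theta}: an aperiodic tiling grown from a seed}\label{sec:tiling}

\begin{lemma}\label{lem:tiling}
There are a finite set $\Theta$, a family $(\theta_{i,t})_{1\leq i\leq t}$ of elements of $\Theta$, and maps $\alpha,\beta:\Theta\to\Theta$ and $\tau:\Theta^3\to\Theta\sqcup\{\bot\}$ with the following properties.
\begin{enumerate}
\item For all $t\geq1$,
\begin{align*}
\theta_{1,t+1}&=\alpha(\theta_{1,t}),\\
\theta_{i,t+1}&=\tau(\theta_{i-1,t+1},\theta_{i,t},\theta_{i-1,t})\qquad(2\leq i\leq t),\\
\theta_{t+1,t+1}&=\beta(\theta_{t,t+1}).
\end{align*}
\item Call $z\in\Theta^{\Z^2}$ a \emph{$\tau$-tiling} if $z_{i,t}=\tau(z_{i-1,t},z_{i,t-1},z_{i-1,t-1})$ for all $i,t$. No $\tau$-tiling has a horizontal period.
\end{enumerate}
\end{lemma}

The rest of this subsection proves the lemma. Only its statement is used afterwards.

\paragraph{The tiles.}
For $1\leq i\leq t$, put $a=\nu(i)$, $b=\nu(t)$ and $c=\nu(t-i)$. These are the levels of the column, the row and the diagonal through $(i,t)$. The tile $\theta_{i,t}$ consists of nine fields:
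\begin{align*}
P&=(i \bmod 2,\ t\bmod 2), & e&=\sgn(a-b), & D&=\lfloor i/2^c\rfloor \bmod 2,\\
H&=\lfloor i/2^b\rfloor \bmod 4, & \lambda&=(i/2^a)\bmod 4, & \xi&=\big[\lfloor 2i/2^b\rfloor\equiv1 \bmod 4\big],\\
V&=\lfloor t/2^a\rfloor \bmod 4, & \mu&=[i\geq 2^b]\,(t/2^b)\bmod 4, & \eta&=\big[\lfloor 2t/2^a\rfloor\equiv1\bmod 4\big].
\end{align*}
We take $D=0$ when $i=t$. Let $\Theta$ be the finite set of tiles obtained in this way.

The cells with $e=0$ are the corners of Robinson's squares, and $\xi$ and $\eta$ are signals that meet at the centre of each square. The field $D$ serves only to make the tiling deterministic.

Below, the subscripts $W$, $S$ and $SW$ refer to the fields at $(i-1,t)$, $(i,t-1)$ and $(i-1,t-1)$.

\begin{claim}\label{claim:relations}
At every cell $(i,t)$ with $2\leq i<t$:
\begin{enumerate}
\item[(R1)] $P=P_W+(1,0)=P_S+(0,1)$. If $P=(1,1)$, then $e=0$.
\item[(R2)] $H=H_W+[e\neq-1]$, $\ V=V_S+[e\neq1]$ and $D=D_{SW}+[e\neq0]$.
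\item[(R3)] $\lambda=\lambda_S$. If $e\neq0$ or $\mu_W\neq0$, then $\mu=\mu_W$. If $e=0$, then $H=\lambda$ and $V=\mu$, and both values are odd.
\item[(R4)] If $e=0$, then $\xi=\eta=0$. Otherwise, $\xi=1$ if $(e,V,\lambda)=(-1,2,1)$ and $\xi=\xi_W$ if not; likewise, $\eta=1$ if $(e,H,\mu)=(1,2,1)$ and $\eta=\eta_S$ if not.
\item[(R5)] If $\xi_W=\eta_S=1$, then $e=0$.
\item[(R6)] If $e=0$, then $H_W$ and $V_S$ are even. If $e=1$, then $H_W$ is odd and $D_{SW}=1$. If $e=-1$, then $V_S$ is odd and $D_{SW}=0$.
\end{enumerate}
\end{claim}

\begin{proof}
(R1) is immediate. For (R2), note that $\lfloor n/2^k\rfloor-\lfloor(n-1)/2^k\rfloor=[\nu(n)\geq k]$, and that $c=\min(a,b)$ if $a\neq b$ while $c>a$ if $a=b$. For (R3), the field $\mu$ changes along a row only at $i=2^b$, where $e=0$ and $\mu_W=0$. The other assertions of (R3) are read off the definitions.

For (R4), first let $b=0$. Then $\xi=0$ and $e\neq-1$ on the whole row. Now let $b\geq1$. From $i-1$ to $i$, the integer $\lfloor 2i/2^b\rfloor$ increases by $[a\geq b-1]$. It steps to a value congruent to $1$ modulo $4$ exactly when $a=b-1$ and $\lambda=1$, that is, when $(e,V,\lambda)=(-1,2,1)$. It steps to a value congruent to $2$ exactly when $e=0$. This proves the rule for $\xi$. The rule for $\eta$ is symmetric, since $e=1$ implies $i\geq2^b$.

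For (R5), if $\xi_W=1$, then $b\geq1$ and $\lfloor2i/2^b\rfloor$ is congruent to $1$ or $2$ modulo $4$, so $a\leq b$. In the same way, $\eta_S=1$ gives $b\leq a$.

Finally, if $e=0$, then $H$ and $V$ are odd. If $e=1$, then $c=b<a$, so $H$ is even and $D=0$. If $e=-1$, then $c=a<b$, so $V$ is even and $D=1$. Together with (R2), this gives (R6).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tiling}]
\emph{Property 1.} The three conclusions in (R6) are mutually exclusive, so the tiles at $W$, $S$ and $SW$ determine $e$. By (R1)--(R4), they then determine every other field. We may thus define $\tau$ by the formula in Property~1 on the triples that occur there, and set $\tau=\bot$ on all other triples.

In the column $i=1$, all fields depend only on $t\bmod4$, which is the field $V$. This defines $\alpha$. At a cell $(t,t)$ with $t\geq2$, we have
\[ P=P_W+(1,0),\qquad e=D=\xi=\eta=0,\qquad H=V=\lambda=\mu=H_W+1. \]
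This defines $\beta$. We extend $\alpha$ and $\beta$ arbitrarily to $\Theta$.\smallskip

\emph{Property 2.} By the definition of $\tau$, a $\tau$-tiling satisfies (R1)--(R5) at every cell. We show by induction on $k$ that, for a suitable choice of origin,
\[ e(i,t)=\sgn\big(\nu(i)-\nu(t)\big)\quad\text{whenever }\min\big(\nu(i),\nu(t)\big)<k\text{ or }\nu(i)=\nu(t)=k. \tag{$*_k$}\]
For $k=0$, this follows from (R1).

Assume $(*_k)$ and consider a row $t$ with $\nu(t)=k$. On this row, $e=-1$ where $\nu(i)<k$ and $e=0$ where $\nu(i)=k$. Let $\nu(i)>k$. By (R3), $H$ is odd at $i-2^k$ and at $i+2^k$. By (R2), it is then odd at $i-1$ and even at $i$. The first fact and the second together exclude $e(i,t)=-1$, and the second excludes $e(i,t)=0$. So $e(i,t)=1$. The same argument applies to columns, with $V$ in place of $H$. Hence the formula for $e$ holds whenever $\min(\nu(i),\nu(t))\leq k$.

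In particular, on a row of valuation $k$, the field $H$ increases by one at each multiple of $2^k$ and is constant in between. The same holds for $V$ on a column of valuation $k$. By (R3), $\lambda$ is constant on each column, and $\mu$ is constant on each row of valuation $k$. Also by (R3), where such a row meets a column of valuation $k$, we have $\lambda=H$ and $\mu=V$. So $\lambda$ alternates between $1$ and $3$ on successive columns of valuation $k$, and $\mu$ does the same on successive rows of valuation $k$. Move the origin by $0$ or $2^{k+1}$ in each coordinate, so that $\lambda\equiv i/2^k$ and $\mu\equiv t/2^k$ modulo $4$ on these columns and rows. This preserves what we have proved about $e$.

Now let $\nu(i)=\nu(t)=k+1$. At $(i-2^k,t-2^k)$ we have $H=V=1$. At $(i-2^k,t)$ we therefore have $(e,V,\lambda)=(-1,2,1)$, so $\xi=1$ there. The cells strictly between $(i-2^k,t)$ and $(i,t)$ have $e=-1$, so $\xi(i-1,t)=1$ by (R4). Symmetrically, $\eta(i,t-1)=1$. Then (R5) gives $e(i,t)=0$, which proves $(*_{k+1})$.

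For every $k$, we have found a row on which the cells with $e=0$ form exactly one coset of $2^{k+1}\Z$. A horizontal period would thus be divisible by every power of $2$.
\end{proof}

\subsection{\texorpdfstring{$\mathcal S$}{S}: the desired program}\label{sec:process}

A \emph{state} is a row $(\kappa_i,w_i)_{i\in\Z}$ with $\kappa_i\in\{\bullet,0,1,2\}$ and $w_i\in\Theta$. The cell $i$ is \emph{marked} if $\kappa_i\neq\bullet$. A \emph{segment} consists of a marked cell and the unmarked cells that follow it, up to the next mark. Its \emph{appetite} is the value of its mark. A segment is \emph{sated} if its appetite is $0$, and \emph{hungry} otherwise.

The last layer of each row of $\mathcal S$ holds a state. One row computes the next state from the previous one in four steps, which together form a \emph{round}. In each step, $(\kappa_i,w_i)$ denotes the most recently computed state. Every auxiliary sequence and every intermediate state has its own layer.

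Each step is followed by a description, in italics, of its effect on a periodic state with at least one mark. Such a state is partitioned into finite segments.

\paragraph{Step 1: advance.} Extend $\tau$ by $\tau(\bot,\cdot,\cdot)=\bot$, and compute from left to right
\[ u_i=\begin{cases}\alpha(w_i)&\text{if $i$ is marked,}\\ \tau(u_{i-1},w_i,w_{i-1})&\text{otherwise.}\end{cases}\]
\emph{Each segment computes its next row of tiles, independently of the others. A fault $\bot$ spreads to the right end of its segment.}

\paragraph{Step 2: shatter.} Compute from right to left
\[ f_i=\big[\,u_i=\bot,\ \text{ or }\ (\kappa_{i+1}=\bullet\text{ and }f_{i+1}=1)\,\big]. \]
The cell $i$ becomes $(0,\theta_{1,1})$ if $f_i=1$, and $(\kappa_i,u_i)$ otherwise.

\emph{A segment containing a fault shatters: it is replaced by new sated segments of length~$1$. Every other segment adopts the tiles computed in Step~1.}

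\paragraph{Step 3: eat.} Compute from left to right
\[ a_i=\begin{cases}\kappa_i&\text{if $i$ is marked,}\\ a_{i-1}&\text{otherwise,}\end{cases}
\qquad
s_i=\begin{cases}[\kappa_i>0\text{ and }a_{i-1}=0]&\text{if $i$ is marked,}\\ s_{i-1}&\text{otherwise,}\end{cases}\]
with $a_i\in\{0,1,2\}$ and $s_i\in\{0,1\}$. The cell $i$ becomes
\[\begin{cases}
(\kappa_{i+1}-1,\ w_{i+1})&\text{if $s_{i+1}=1$ and the cells $i$, $i+1$ are both marked,}\\
(\kappa_{i+1},\ w_{i+1})&\text{if $s_{i+1}=1$ and they are not both marked,}\\
(\bullet,\ \beta(w_i))&\text{if $s_{i+1}=0$ and $s_i=1$,}\\
(0,\ w_i)&\text{if $s_{i+1}=s_i=0$ and $i$ is marked,}\\
(\bullet,\ w_i)&\text{if $s_{i+1}=s_i=0$ and $i$ is unmarked.}
\end{cases}\]
\emph{We have $s=1$ exactly on the hungry segments whose left neighbour is sated. No two of these are adjacent. Each of them moves one cell to the left, overwriting the last cell of its neighbour, and uses $\beta$ to fill the cell it has vacated. If the neighbour had length $1$, it is removed and the appetite of the eater drops by one. A hungry segment whose left neighbour is hungry does not move, and becomes sated.}

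\paragraph{Step 4: spawn.} Compute $\ell_i\in\{0,1,2\}$ from left to right by
\[ \ell_i=\begin{cases}\ell_{i-1}&\text{if }\kappa_i=\bullet,\\ \min(2,\ell_{i-1}+1)&\text{if }\kappa_i=0,\\ 0&\text{if }\kappa_i\in\{1,2\}.\end{cases}\]
Compute $r_i$ from right to left by the same formula, with $r_{i+1}$ in place of $\ell_{i-1}$. Call $i$ \emph{eligible} if it is marked and $\ell_{i-1}=r_i=2$. Compute from left to right
\begin{equation}\label{eq:parity}
o_i=o_{i-1}+[\,i\text{ is eligible}\,]\bmod 2.
\end{equation}
Call $i$ \emph{selected} if it is eligible and $o_i=1$. For each selected $i$, the cell $i-1$ becomes $(2,\theta_{1,1})$. The other cells are unchanged.

\emph{A boundary between segments is eligible exactly when the two segments on its left and the two segments on its right are all sated. Every second eligible boundary is selected. The cell just before a selected boundary becomes a new segment of length $1$ and appetite $2$. If this cell was a whole segment, we say that the new segment has removed it.}\medskip

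These rules define a sweep program $\mathcal S$ of radius $1$ with ten layers. We complete them arbitrarily on the inputs for which they are undefined, as these do not occur in runs.

Here is the intended life of a spawned segment $E$, which replaces two segments $A$ and $B$:
\[ |AA|BBB|\ \to\ |AA|BB|E|\ \to\ |AA|B|EE|\ \to\ |AA|EEE|\ \to\ |A|EEEE|\ \to\ |EEEEE|. \]

\subsection{Proof that no run of \texorpdfstring{$\mathcal S$}{S} has a period}\label{sec:proof}

Suppose for a contradiction that some run of $\mathcal S$ has a horizontal period $(N,0)$. All of its layers are then $N$-periodic along each row.

By the descriptions above, a periodic state that has a mark still has one after each step. We first exclude runs without marks.

\begin{claim}\label{claim:unmarked}
Some state of the run has a mark.
\end{claim}

\begin{proof}
Suppose not. In every round we then have $f=0$ everywhere, so $u_i=\tau(u_{i-1},w_i,w_{i-1})$ belongs to $\Theta$ for all $i$. In Step~3 the sequence $s$ is constant, so the whole row is either unchanged or shifted by one cell. Step~4 changes nothing. Translate each row of tiles so as to undo the accumulated shifts. The result is a $\tau$-tiling with period $(N,0)$, contrary to Lemma~\ref{lem:tiling}.
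\end{proof}

Fix a round after which all states have marks, and follow the segments from then on. Translation by $N$ commutes with their evolution, so we can count segments and events modulo $N$. At any time there are between $1$ and $N$ segments modulo $N$, each of length at most $N$.

We will use three facts about Steps 3 and 4. A sated segment stays sated. Only sated segments lose cells, and they lose them at their right end. In Step~3, a hungry segment either gains one cell or becomes sated without changing its length.

\begin{claim}\label{claim:shatter}
Shattering occurs in only finitely many of the subsequent rounds.
\end{claim}

\begin{proof}
Call a segment of length $L$ \emph{clean} if its tiles are $\theta_{1,t}\cdots\theta_{L,t}$ for some $t\geq L$, with $t=L$ if the segment is hungry. The segments created in Steps 2 and 4 are clean, with $t=L=1$. They are either unchanged or removed during the rest of that round.

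Consider a segment that is clean at the start of a round. By Lemma~\ref{lem:tiling}, Step~1 computes $\theta_{1,t+1}\cdots\theta_{L,t+1}$, so the segment does not shatter. If it eats in Step~3, then $L=t$, and its tiles become $\theta_{1,t+1}\cdots\theta_{t+1,t+1}$. If it does not eat, then it is sated after Step~3. A clean sated segment remains clean when it is shortened at its right end. So the segment is clean at the end of the round, unless it has been removed.

Hence only the segments present at the start can ever shatter. There are at most $N$ of them modulo $N$, and each ceases to exist when it shatters.
\end{proof}

From now on, we consider only the rounds after the last shattering.

\begin{claim}\label{claim:two}
A segment spawned in one of these rounds remains hungry until it has removed at least two segments.
\end{claim}

\begin{proof}
Let $E$ be spawned at a boundary preceded by the sated segments $A$ and $B$, in this order. The boundary between $A$ and $B$ is not selected in the same round, because consecutive eligible boundaries have different values of $o$. After that round, the segments $A,B,E$ are therefore consecutive. If $B$ had length $1$, then $E$ has already removed it, and $A,E$ are consecutive.

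We check by induction that, as long as $A$ exists, $E$ is hungry and nothing lies between $A$ and $E$ except what remains of $B$. In Step~3, the left neighbour of $E$ is sated, so $E$ eats. Its appetite drops only when it removes that neighbour, so it is at least $1$ until $A$ is removed. In Step~4, each boundary between $A$ and $E$ has $E$ among the two segments on its right, and so is not eligible.

It follows that $A$ and $B$ lose cells only to $E$, and that $E$ is hungry until it has removed both.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider any finite number of consecutive rounds after the last shattering. Let $C$ and $R$ be the numbers of segments spawned and removed during these rounds, modulo $N$. At most $N$ segments are hungry at the end, so Claim~\ref{claim:two} gives $R\geq2(C-N)$. At least one segment remains, so
\[ 1\leq N+C-R\leq 3N-C. \]
Thus $C<3N$, and spawning eventually stops.

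From then on, no hungry segment is created. A segment that stays hungry gains one cell per round, and its length is at most $N$. So after $N$ further rounds, all segments are sated. In the next round every boundary is eligible, and by \eqref{eq:parity} every second one is selected. A segment is spawned, which is a contradiction.

No run of $\mathcal S$ has a horizontal period, so no run is fully periodic. Let $G$ be the automaton of $\mathcal S$. It is surjective by Lemma~\ref{lem:solve}. Its fibre $G^{-1}(\zero)$ is the SFT of runs, and by Proposition~\ref{prop:oneperiod} no configuration of this SFT has a period.
\end{proof}

\section{Finite configurations, small alphabets and higher dimension}\label{sec:finite}

\begin{theorem}\label{thm:finite}
For every $d\geq2$ and every finite alphabet $\Gamma\supseteq\{0,1\}$, there is a cellular automaton $G'$ on $\Gamma^{\Z^d}$ with $G'(\zero)=\zero$ such that:
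\begin{enumerate}
\item $G'_F$ is bijective, and hence $G'$ is surjective;
\item $G'_P$ is not surjective.
\end{enumerate}
For $d=2$, some fully periodic configuration has only aperiodic preimages.
\end{theorem}

\begin{proof}
Let $d=2$. Add letters to the layers of $\mathcal S$ so that their sizes are powers of $2$, and extend the rules so that they never output a new letter. This does not change the set of runs. The automaton $G$ of Theorem~\ref{thm:main} may therefore be taken on the alphabet $\{0,1\}^n$, with neighbourhood $\{-1,0,1\}^2$.

Put $L=2n+2$. A \emph{box} is an occurrence of a pattern on $\{0,\dots,L\}^2$ that has $1$ on its border, arbitrary bits in the cells $(2j,2)$ for $1\leq j\leq n$, and $0$ elsewhere. These $n$ bits are the \emph{content} of the box.

Each border cell of a box is a $1$ with another $1$ among its four neighbours, and no interior cell has this property. So the border of a box never meets the interior of another. Since all boxes have the same size, the interior of a box is then disjoint from every other box.

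Consequently, rewriting contents does not change the set of positions of boxes. Indeed, existing boxes remain boxes. A box at any other position would avoid their interiors, and so would have been present before the rewriting.

Call a box at position $v$ \emph{active} if there are boxes at all positions $v+Lu$, $u\in\{-1,0,1\}^2$. The automaton $G'$ rewrites the content of each active box by applying the local rule of $G$ to these nine contents. It changes nothing else, so $G'(\zero)=\zero$.

Any preimage of a configuration $y$ has its boxes at the same positions as $y$, and differs from $y$ only in the contents of active boxes. If $y$ is finite, it has finitely many boxes. Apply Lemma~\ref{lem:solve} in each coset of $L\Z^2$, taking for $S$ the set of active boxes in that coset. This shows that $y$ has exactly one preimage, which is finite. So $G'_F$ is bijective.

Now let $y$ have a box with content $0$ at every point of $L\Z^2$, neighbouring boxes sharing a side. This configuration is fully periodic. In any preimage $x$ of $y$, the contents of these boxes form a run of $\mathcal S$. If $p$ were a period of $x$, then so would be $Lp$, and $p$ would be a period of this run. Hence $x$ is aperiodic.

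For $d>2$, apply the two-dimensional automaton separately to each plane $\Z^2\times\{v\}$, $v\in\Z^{d-2}$. The result is still bijective on finite configurations. The configuration that equals $y$ on every plane is fully periodic. None of its preimages has a period in $\Z^2\times\{0\}$, so none is fully periodic.
\end{proof}

\section{The periodic Domino problem for fibres}\label{sec:undec}

Since periodic preimages may fail to exist, one can ask for an algorithm that finds out whether they do. We show that there is none, using the following result.

\begin{theorem}[Mazoyer and Rapaport \cite{MR}]\label{thm:MR}
It is undecidable whether all spatially periodic configurations of a given one-dimensional cellular automaton eventually reach one and the same fixed point.
\end{theorem}

\begin{theorem}\label{thm:undec}
The following recursively enumerable problem is undecidable.
\begin{description}
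\item[Input:] A sweep program, and thus a surjective cellular automaton $G$ on $\Z^2$.
\item[Output:] Does $G^{-1}(\zero)$ contain a fully periodic configuration?
\end{description}
In particular, no computable function of $G$ bounds the periods needed for such a preimage.
\end{theorem}

\begin{proof}
Let $\varphi$ be a one-dimensional cellular automaton. The orbit of a uniform configuration consists of uniform configurations, so we can check whether it reaches a fixed point. If it does not, the question in Theorem~\ref{thm:MR} has a negative answer. We may therefore assume that $\varphi(\zero)=\zero$, and the question becomes whether every periodic configuration reaches $\zero$.

Define a program $\mathcal S_\varphi$ by making two changes to $\mathcal S$. Add a first layer $z$, each row of which is the image under $\varphi$ of the previous one. At the cells where $z_i\neq0$, replace \eqref{eq:parity} by $o_i=0$.

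Suppose that every periodic configuration reaches $\zero$. In a fully periodic run of $\mathcal S_\varphi$, the layer $z$ must then vanish. The other layers would form a fully periodic run of $\mathcal S$, which does not exist.

Suppose instead that some $N$-periodic configuration never reaches $\zero$. Start from an $N$-periodic row that has this configuration on the layer $z$ and the state $(0,\theta_{1,1})$ in every cell. An $N$-periodic row with a mark, whose layer $z$ lies on this orbit, has an $N$-periodic successor of the same kind. Indeed:
\begin{itemize}
\item the sweeps $u$, $f$, $a$ and $s$ restart in every segment;
\item the values of $\ell$ and $r$ are determined by the two nearest marks on the relevant side;
\item the sweep $o$ now restarts at least once in each period.
\end{itemize}
We obtain an infinite sequence of $N$-periodic rows. Two of them are equal, and repeating the rows between them gives a fully periodic run.

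So $\mathcal S_\varphi$ has a fully periodic run if and only if some periodic configuration does not reach $\zero$ under $\varphi$. A computable bound on the periods would decide this by exhaustive search.
\end{proof}

\section{Complexity and aperiodic configurations}\label{sec:complexity}

For a $\Z^d$ subshift $X$, let $N_X(n)$ be the number of patterns on $\{0,\dots,n-1\}^d$ that appear in $X$, and put $h_{d-1}(X)=\limsup_n n^{1-d}\log N_X(n)$. Callard and Hellouin de Menibus proved that a sofic subshift with $h_{d-1}(X)=+\infty$ contains an aperiodic configuration, and conjectured that this holds for all subshifts \cite[Section 5]{CH}.

This criterion does not apply to our fibres. By Lemma~\ref{lem:solve}, a square pattern of a run is determined by a frame of bounded width around it, so $h_1$ is finite. However, the same method of determining cells one after the other proves their conjecture.

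\begin{proposition}
Let $X$ be any $\Z^d$ subshift. If $h_{d-1}(X)=+\infty$, then $X$ contains an aperiodic configuration.
\end{proposition}

\begin{proof}
Suppose that every configuration of $X$ has a period. Order $\Z^d$ lexicographically, and let $x,y\in X$ agree on all cells $v<0$. Choose a period $p<0$ of $x$ and a period $q<0$ of $y$. Then $p+q<0$, and
\[ x_0=x_p=y_p=y_{p+q}=x_{p+q}=x_q=y_q=y_0. \]
By compactness, there is a finite set $U$ of negative cells such that any two configurations of $X$ that agree on $U$ also agree at $0$.

Let $Q=\{0,\dots,n-1\}^d$. Going through $Q$ in increasing order shows that a pattern of $X$ on $Q$ is determined by its values at the cells $v\in Q$ with $v+U\not\subseteq Q$. There are $O(n^{d-1})$ such cells, so $h_{d-1}(X)$ is finite.
\end{proof}

\section{Open problems}

One of the three implications from \cite{Kari05} remains: does injectivity of $G_P$ imply surjectivity of $G_F$? The automata of Theorem~\ref{thm:finite} are bijective on finite configurations, so they give no information on this question.

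For $d\geq3$, our fibres contain no fully periodic configuration, but they do contain configurations with a period transverse to the planes. Is there a surjective automaton on $\Z^3$ for which every configuration of $G^{-1}(\zero)$ is aperiodic? A construction along the present lines would have to synchronise the planes, which seems to require merging two-dimensional regions.

Finally, surjectivity of $G$ is a $\Pi^0_1$ property, whereas the obvious upper bound for surjectivity of $G_P$ is $\Pi^0_2$. Now that the two properties are known to differ, it is natural to ask whether the second is $\Pi^0_2$-complete. We also do not know whether the $\Sigma^1_1$-completeness proved in \cite{CH} persists, in high dimension, for fibres of surjective automata.

\end{document}
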